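\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{theoremA}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{hp}[lemma]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{notation}[lemma]{Notation}

\newcommand{\C}{\mathrm{C}}
\newcommand{\Z}{\mathrm{Z}}
\newcommand{\GF}{\mathrm{GF}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\g}{\mathfrak{g}}

\title[Derived length and fixed-point-free automorphisms]{The derived length of $p$-groups with a fixed-point-free automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the problem of bounding the derived length of a finite $p$-group in terms of the order $n$ of a fixed-point-free automorphism. For every $n$, we obtain such a bound for all primes $p\geq 2n-2$ and for all primes $p\equiv 1 \bmod n$.
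\end{abstract}

\maketitle

\section*{Introduction}

An automorphism $\varphi$ of a group or of a Lie ring is \emph{fixed-point-free} if it moves every non-trivial element. A finite group with a fixed-point-free automorphism of order $n$ is soluble by a theorem of Rowley (\cite{Row}), and its Fitting height is bounded in terms of $n$ by a theorem of Dade (\cite{Dade}). Whether its derived length is also bounded in terms of $n$ is therefore a question about finite $p$-groups. For Lie rings the answer is positive, as Kreknin showed in 1963 (\cite{Kr}). The corresponding problem for groups has been open since then; see the books \cite{Kh93,Kh98}.

The obstacle is that the associated Lie ring of a $p$-group records its nilpotency class but may have much smaller derived length. If $n$ is prime then the class itself is bounded, by the work of Higman (\cite{Hig}), and the case $n=4$ was settled by Kov\'acs (\cite{Kov}). These are the only orders $n>1$ for which we know of a solution. For arbitrary $n$, Kreknin's theorem carries over to torsion-free nilpotent groups and to $p$-groups of class less than $p$, through the Mal'cev and Lazard correspondences. Shalev (\cite{Sh}) obtained a bound that depends also on the rank of the group.

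In this paper we solve the problem for every $n$ and all primes $p\geq 2n-2$, with no assumption on the class or on the rank. The primes below this threshold are covered only in part.

Our use of eigenvalues resembles the argument by which Grazian (\cite[Section 6]{Gr}) shows that essential subgroups of rank $3$ are normal in a $p$-group of sectional rank $3$ when $p\geq 5$. She lifts an automorphism along a tower of normalizers and records the powers of a generator of $\GF(p)^\times$ by which it acts on successive sections. A commutator must then vanish whenever the product of two eigenvalues is not available further down. This principle is also the basis of \cite{Hig} and \cite{Kr}. We apply it to elements of the group and of its group ring, where the derived length is still visible.

By an \emph{eigenvalue} of an automorphism $\varphi$ of a finite $p$-group we mean an eigenvalue, in the algebraic closure of $\GF(p)$, of the map induced by $\varphi$ on some $\varphi$-invariant elementary abelian section. A fixed-point-free automorphism of order $n$ has at most $n-1$ eigenvalues, and our bounds depend only on this number. When the eigenvalues lie in the prime field, as they do in the argument of \cite{Gr}, we recover the bound of Kreknin and Shalev for Lie rings.

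\begin{theoremA}\label{split}
Let $P$ be a finite $p$-group with a fixed-point-free automorphism that has at most $s$ eigenvalues, all lying in $\GF(p)$. Then $P$ has derived length at most $2^s-1$. In particular, if the automorphism has order $n$ dividing $p-1$, then $P$ has derived length at most $2^{n-1}-1$.
\end{theoremA}

The proof of Theorem \ref{split} uses subgroups that separate the eigenvalues from one another, and these do not exist in general. We replace them by a criterion valid for every prime. It says that the derived length is bounded as soon as there is a normal generating set in which $t$ elements generate a subgroup whose class is subexponential in $t$.

\begin{theoremA}\label{criterion}
Let $P$ be a finite $p$-group with a fixed-point-free automorphism $\varphi$ that has at most $s\geq 1$ eigenvalues, and set $k=2^s-1$ and $m=sk2^k$. Let $X$ be a subset of $P$ that is invariant under conjugation, inversion and $\varphi$. Suppose that, for some $j\geq 1$, every subgroup generated by at most $1+js2^{m+1}$ elements of $X$ has class less than $2^j$. Then $\langle X\rangle$ has derived length at most $jm$.
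\end{theoremA}

Slow growth of the class was linked to solubility by Gupta and Newman (\cite{GN}) for groups of exponent $4$. To find a suitable set $X$ we look at the eigenvalues of largest multiplicative order. These give rise to elements of the group ring that act nilpotently with index at most $s$. If $p\geq 2s$, we deduce that the class grows polynomially (Theorem \ref{growth}), using a leading-term argument in the spirit of Levi's work on differential ideals (\cite{Levi}). Together with Theorem \ref{criterion}, this gives our main result.

\begin{theoremA}\label{main}
Let $P$ be a finite $p$-group with a fixed-point-free automorphism that has at most $s$ eigenvalues. If $p\geq 2s$, then $P$ has derived length at most $2^{2^{s+3}}$. In particular, if the automorphism has order $n$ and $p\geq 2n-2$, then $P$ has derived length at most $2^{2^{n+2}}$.
\end{theoremA}

The results of Rowley and Dade now extend the conclusion to arbitrary finite groups.

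\begin{theoremA}\label{finite}
Let $G$ be a finite group with a fixed-point-free automorphism of order $n$. Suppose that every prime divisor $p$ of $|G|$ satisfies $p\geq 2n-2$ or $p\equiv 1\bmod n$. Then $G$ is soluble of derived length bounded in terms of $n$ alone.
\end{theoremA}

The classification of finite simple groups enters only in Theorem \ref{finite}, through \cite{Row}.

Thus for each $n$ the problem is reduced to finitely many primes, all smaller than $2n-2$. For example, take $n=6$, the first order not covered by \cite{Hig} and \cite{Kov}. If $p\leq 3$, then a suitable power of the automorphism is fixed-point-free of order at most $3$ (Lemma \ref{reduction}). The prime $7$ is covered by Theorem \ref{split}, and the primes $p\geq 11$ by Theorem \ref{main}. Only $p=5$ remains. We do not know whether the restriction on $p$ can be removed in general. Remark \ref{small} shows where our argument needs it.

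\vspace{2mm}
\emph{Organization of the paper.} Section 1 collects properties of eigenvalues and recalls Kreknin's theorem. In Section 2 we lift eigenvectors to group elements and prove Theorem \ref{split}. Section 3 deals with normal generating sets and contains the proof of Theorem \ref{criterion}. In Section 4 we bound the nilpotency index of certain associative algebras. This is applied in Section 5 to the subgroups that carry the eigenvalues of largest order. Theorems \ref{main} and \ref{finite} are proved in Section 6.

\vspace{2mm}
Throughout, $p$ is a prime and $P$ is a finite $p$-group. Maps act on the right and $[x,y]=x^{-1}y^{-1}xy$. We write $H^{(i)}$ and $\gamma_i(H)$ for the terms of the derived and lower central series of a group $H$, and $L(H)=\bigoplus_{i\geq1}\gamma_i(H)/\gamma_{i+1}(H)$ for its associated Lie ring.

\section{Properties of eigenvalues and Kreknin's theorem}

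We refer to \cite{Gor} for standard facts on coprime action. By the Jordan--H\"older Theorem, all the eigenvalues of an automorphism of $P$ occur on the factors of any one invariant normal series with elementary abelian factors.

\begin{lemma}\label{reduction}
An automorphism $\varphi$ of $P$ is fixed-point-free if and only if $1$ is not an eigenvalue of $\varphi$. Moreover, $\varphi$ and its $p'$-part have the same eigenvalues.
\end{lemma}

\begin{proof}
Suppose that $\varphi$ is fixed-point-free. The map $x\mapsto x^{-1}(x\varphi)$ is injective, and hence surjective, on each $\varphi$-invariant subgroup. So it is surjective, and hence injective, on each $\varphi$-invariant section. Thus $1$ is not an eigenvalue. Conversely, a fixed element of order $p$ gives the eigenvalue $1$. Finally, the $p$-part of $\varphi$ commutes with its $p'$-part and is unipotent on each $\varphi$-invariant elementary abelian section.
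\end{proof}

In proving Theorems \ref{split}, \ref{criterion} and \ref{main} we may therefore replace $\varphi$ by its $p'$-part, which is a power of $\varphi$, and work under the following hypothesis.

\begin{hp}\label{hyp}
The automorphism $\varphi$ of $P$ satisfies $\varphi^n=1$, where $n$ is prime to $p$. The set $\Sigma$ of its eigenvalues has at most $s\geq 1$ elements and does not contain $1$. Set $k=2^s-1$ and $m=sk2^k$.
\end{hp}

Hypothesis \ref{hyp} is inherited by every $\varphi$-invariant section of $P$. We assume it for the rest of this section.

\begin{notation}\label{ring}
Let $R=\mathbb{Z}_p[\omega]$, where $\mathbb{Z}_p$ is the ring of $p$-adic integers and $\omega$ is a primitive $n$-th root of unity. Let $F$ be the field $R/pR$. We identify the powers of $\omega$ with their images in $F$, and so regard $\Sigma$ as a subset of $\langle\omega\rangle$. Every $R\langle\varphi\rangle$-module is the direct sum of its eigenspaces for the powers of $\omega$. If $A$ is a $\varphi$-invariant abelian section of $P$, then reduction modulo $p$ shows that only the eigenvalues in $\Sigma$ occur in $A\otimes R$.
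\end{notation}

\begin{lemma}\label{arith}
Let $1\leq t\leq j\leq n-1$ and $1\leq i\leq n-1$. If $i+j\equiv t \bmod n$, then $i>t$ and $j>t$.
\end{lemma}

\begin{proof}
Since $t<i+j<2n$, we have $i+j=n+t$. The claim follows because $i$ and $j$ are smaller than $n$.
\end{proof}

The next result is Kreknin's theorem (\cite{Kr}) in the form given by Shalev (\cite{Sh}). We include the proof, since it serves as the model for Section 2.

\begin{theorem}\label{kreknin}
Let $L=L_0\oplus\dots\oplus L_{n-1}$ be a $\mathbb{Z}/n\mathbb{Z}$-graded Lie ring with $L_0=0$ and with at most $s$ non-zero components. Then $L^{(k)}=0$.
\end{theorem}

\begin{proof}
We may assume that the non-zero components have degrees $t_1<\dots<t_s$. For a graded subring $H$, let $K_r(H)$ be the subring generated by the components $H_{t_i}$ with $i>r$. We show by induction on $r$ that $H^{(2^r-1)}\leq K_r(H)$ for every $H$. This is clear for $r=0$.

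Assume it for some $r<s$, and set $t=t_{r+1}$ and $M=H^{(2^r)}$. Then $M\leq [K_r(H),K_r(H)]$. So $M_t$ is contained in the span of the brackets $[u,v]$ with $u\in H_i$, $v\in H_j$, $j\geq t$ and $i+j\equiv t \bmod n$. By Lemma \ref{arith} we get $M_t\leq K_{r+1}(H)$. Hence
\[H^{(2^{r+1}-1)}=M^{(2^r-1)}\leq K_r(M)\leq K_{r+1}(H).\]
Since $K_s(L)=0$, the theorem follows.
\end{proof}

\begin{notation}
The derived words are defined by $\delta_0(x)=x$ and
\[\delta_{i+1}(x_1,\dots,x_{2^{i+1}})=[\delta_i(x_1,\dots,x_{2^i}),\delta_i(x_{2^i+1},\dots,x_{2^{i+1}})].\]
\end{notation}

\begin{lemma}\label{gain}
Let $M$ be a $\varphi$-invariant subgroup of $P$. Then
\begin{enumerate}
\item $L(M)$ has derived length at most $k$;
\item $M^{(m)}\leq\gamma_{s2^m+1}(M)$;
\item if $M$ is generated by the $\varphi$-orbits of the elements of a set $Y$, then $M$ is generated by $Y\cup Y\varphi\cup\dots\cup Y\varphi^{s-1}$.
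\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Theorem \ref{kreknin} applied to $L(M)\otimes R$.

A value of $\delta_k$ on $M$ lies in $\gamma_{2^k}(M)$, and its image in $\gamma_{2^k}(M)/\gamma_{2^k+1}(M)$ is a value of the Lie word $\delta_k$ on $L(M)$. So part (1) gives $M^{(k)}\leq\gamma_{2^k+1}(M)$. Applying this to $M^{(k)},M^{(2k)},\dots$ in turn, we obtain $M^{(ak)}\leq\gamma_{(2^k+1)^a}(M)$ for every $a\geq 1$. For $a=s2^k$ we have $ak=m$ and
\[(2^k+1)^a=2^m(1+2^{-k})^{s2^k}\geq 2^m2^s>s2^m.\]
This proves part (2).

Finally, $\varphi$ acts semisimply on $M/\Phi(M)$ with at most $s$ eigenvalues. So its minimal polynomial on this quotient has degree at most $s$, and part (3) follows.
\end{proof}

\section{Eigenvalues in the prime field and proof of Theorem \ref{split}}

In this section we work under the following hypothesis.

\begin{hp}
Hypothesis \ref{hyp} holds, $P\neq 1$ and $\Sigma\subseteq\GF(p)$.
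\end{hp}

Then $\varphi^{p-1}$ is trivial on $P/\Phi(P)$, and so on $P$ by \cite[Theorem 5.1.4]{Gor}. Thus we may take $n=p-1$. Choose an integer $w$ that has multiplicative order $n$ modulo $p$ and satisfies $w^n\equiv 1\bmod |P|$.

\begin{definition}
For a $\varphi$-invariant section $H$ of $P$ and $0\leq i\leq n-1$, set
\[X_i(H)=\{x\in H\mid x\varphi=x^{w^i}\}.\]
\end{definition}

Note that $X_i(H)=1$ unless $w^i$ reduces modulo $p$ to an element of $\Sigma$. In particular $X_0(H)=1$. If $H$ is abelian, then it is the direct product of the subgroups $X_i(H)$. In general $X_i(H)$ need not be a subgroup, but each of its elements generates a $\varphi$-invariant subgroup.

\begin{lemma}\label{lift}
Let $H$ be a $\varphi$-invariant section of $P$ and let $N$ be a $\varphi$-invariant normal subgroup of $H$. Then $X_i(H)$ maps onto $X_i(H/N)$. In particular $H$ is generated by the sets $X_i(H)$.
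\end{lemma}

\begin{proof}
Lifting first to $H/(N\cap\Z(H))$ by induction on $|N|$, we may assume that $N\leq\Z(H)$. The map $\theta\colon x\mapsto(x\varphi)^{w^{n-i}}$ is a permutation of $H$ with $\theta^n=1$, and $X_i(H)$ is its set of fixed points. Also $(xz)\theta=(x\theta)(z\theta)$ for all $x\in H$ and $z\in N$, so $\theta$ restricts to an automorphism of $N$.

Let $xN\in X_i(H/N)$. Then $x\theta=xa$ for some $a\in N$, and $x\theta^n=x$ gives $a(a\theta)\cdots(a\theta^{n-1})=1$. Since $n$ is prime to $p$, we have $N=\C_N(\theta)\times[N,\theta]$, and we deduce that $a\in[N,\theta]$. Thus $a=z(z\theta)^{-1}$ for some $z\in N$, and $(xz)\theta=xz$.

The last statement follows on taking $N=\Phi(H)$.
\end{proof}

\begin{lemma}\label{step}
Let $1\leq t\leq n-1$ and let $H$ be a $\varphi$-invariant subgroup of $P$ generated by the sets $X_j(H)$ with $j\geq t$. Set $K=\langle X_j(H)\mid j>t\rangle$. Then $X_t(H)\cap [H,H]\subseteq K$.
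\end{lemma}

\begin{proof}
Write $\gamma_c=\gamma_c(H)$ and let $x\in X_t(H)\cap\gamma_2$. Since $H$ is nilpotent, it is enough to show that $x\in K\gamma_c$ implies $x\in K\gamma_{c+1}$ for every $c\geq 2$.

Suppose $x\in K\gamma_c$. Applying Lemma \ref{lift} to $K/(K\cap\gamma_c)\cong K\gamma_c/\gamma_c$, we can write $x=yz$ with $y\in X_t(K)$ and $z\in\gamma_c$. As $z$ is central modulo $\gamma_{c+1}$ and both $x$ and $y$ lie in $X_t(H)$, we get $z\gamma_{c+1}\in X_t(\gamma_c/\gamma_{c+1})$.

Commutation induces a $\varphi$-equivariant bilinear map from $\gamma_{c-1}/\gamma_c\times H/\gamma_2$ to $\gamma_c/\gamma_{c+1}$ whose image generates $\gamma_c/\gamma_{c+1}$. Hence $X_t(\gamma_c/\gamma_{c+1})$ is generated by the commutators $[u,v]$ with
\[1\neq u\in X_i(\gamma_{c-1}/\gamma_c),\qquad 1\neq v\in X_j(H/\gamma_2),\qquad i+j\equiv t\bmod n.\]
Here $i\neq 0$, and $j\geq t$ by the assumption on $H$. So $i,j>t$ by Lemma \ref{arith}, and by Lemma \ref{lift} both $u$ and $v$ have representatives in $K$. Therefore $z\in K\gamma_{c+1}$ and $x\in K\gamma_{c+1}$.
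\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{split}}]
We may assume that $\Sigma$ consists of the residues of $w^{t_1},\dots,w^{t_s}$, where $1\leq t_1<\dots<t_s\leq n-1$. For a $\varphi$-invariant subgroup $H$ of $P$, set $K_r(H)=\langle X_{t_i}(H)\mid i>r\rangle$. We claim that $H^{(2^r-1)}\leq K_r(H)$ for every such $H$ and every $r\leq s$. For $r=0$ this is Lemma \ref{lift}.

Assume the claim for some $r<s$ and set $M=H^{(2^r)}\leq[K_r(H),K_r(H)]$. Lemma \ref{step}, applied to $K_r(H)$ with $t=t_{r+1}$, shows that $X_t(M)\subseteq K_{r+1}(H)$. Hence
\[H^{(2^{r+1}-1)}=M^{(2^r-1)}\leq K_r(M)\leq K_{r+1}(H).\]
The claim follows by induction, and it gives $P^{(2^s-1)}\leq K_s(P)=1$.
\end{proof}

\section{Normal generating sets and proof of Theorem \ref{criterion}}

In this section we work under the following hypothesis.

\begin{hp}
Hypothesis \ref{hyp} holds and $X$ is a subset of $P$ that is invariant under conjugation, inversion and $\varphi$. Set $g=s2^m$.
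\end{hp}

Recall that if a nilpotent group $U$ is generated by a set $Y$, then $\gamma_c(U)$ is generated by the left-normed commutators of weight at least $c$ with entries in $Y$.

\begin{lemma}\label{normalset}
If $Y$ is a subset of $P$ that is invariant under conjugation, then $\langle Y\rangle^{(i)}$ is generated by the values of $\delta_i$ on $Y$.
\end{lemma}

\begin{proof}
The set $\{[y,y']\mid y,y'\in Y\}$ is again invariant under conjugation. So it generates a normal subgroup, modulo which $\langle Y\rangle$ is abelian. This proves the case $i=1$, and the general case follows by induction.
\end{proof}

\begin{definition}
For $i\geq 0$, let $Y_i$ be the set of left-normed commutators $[x_1,\dots,x_c]$ with entries in $X$ such that
\[c\geq 2^i\qquad\text{and}\qquad|\{x_1,\dots,x_c\}|\leq 1+2gi.\]
Commutators of weight $1$ are the elements of $X$. Set $N_i=\langle Y_i\rangle$.
\end{definition}

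Each $Y_i$ is invariant under conjugation and under $\varphi$, and $N_0=\langle X\rangle$. An element of $Y_i$ can now be described in two ways. It is a commutator of large weight, and it is also a product of at most two elements of $X$, because $[u,x]=(x^{-1})^ux$. The next proof uses the first description for one element and the second for all the others.

\begin{lemma}\label{doubling}
We have $N_i^{(m)}\leq N_{i+1}$ for every $i\geq 0$.
\end{lemma}

\begin{proof}
Let $y_1,\dots,y_{2^m}\in Y_i$ and let $M$ be the subgroup generated by their $\varphi$-orbits. By Lemma \ref{gain}(3), the group $M$ is generated by a subset $Y$ of $Y_i$ with $|Y|\leq g$. By Lemma \ref{gain}(2) we have $\delta_m(y_1,\dots,y_{2^m})\in\gamma_{g+1}(M)$. In view of Lemma \ref{normalset}, it remains to show that $N_{i+1}$ contains every left-normed commutator $u$ of weight greater than $g$ with entries in $Y$.

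Some $y\in Y$ occurs at least twice among the entries of $u$. Write $y$ as a commutator of weight at least $2^i$ in at most $1+2gi$ elements of $X$. Write each of the other members of $Y$ as a product of at most two elements of $X$. Let $U$ be the subgroup generated by all the elements of $X$ used in these expressions. Their number is at most $1+2g(i+1)$, and so $\gamma_{2^{i+1}}(U)\leq N_{i+1}$. All the entries of $u$ lie in $U$, and two of them lie in $\gamma_{2^i}(U)$. Therefore $u\in\gamma_{2^{i+1}}(U)\leq N_{i+1}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{criterion}}]
Since $2g=s2^{m+1}$, the assumption gives $N_j=1$. Hence $\langle X\rangle^{(jm)}=N_0^{(jm)}\leq N_j=1$ by Lemma \ref{doubling}.
\end{proof}

\section{Algebras generated by nilpotent elements}

In this section $F$ can be any field of characteristic $p$. The point of the two results below is that their bounds are polynomial in the number $r$ of generators.

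\begin{lemma}\label{levi}
Let $x_1,\dots,x_r$ be elements of an associative $F$-algebra such that $x_i^e=0$ for every $i$, where $1\leq e<p$. Suppose that the Lie algebra they generate is nilpotent of class at most $c\geq 1$. Then every product of $erc^2$ factors from $\{x_1,\dots,x_r\}$ is zero.
\end{lemma}

\begin{proof}
Let $L_d$ be the span of the Lie commutators of weight $d$ in the $x_i$. Then $[L_d,L_{d'}]\leq L_{d+d'}$, $L_d=0$ for $d>c$, and $L_d=\sum_i[L_{d-1},x_i]$ for $d\geq 2$.

Suppose that some product of $D$ of the $x_i$ is non-zero. Consider all the tuples $(u_1,d_1,\dots,u_q,d_q)$ with
\[u_a\in L_{d_a},\qquad d_1+\dots+d_q=D,\qquad u_1\cdots u_q\neq 0.\]
Choose one for which $d_1^2+\dots+d_q^2$ is maximal, and set $u=u_1\cdots u_q$. Replacing two adjacent factors by their Lie commutator increases the sum of squares, and so gives zero. Hence $u$ does not depend on the order of its factors.

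By linearity we may assume that, for each $a$, there is an index $i$ such that $u_a=x_i$ (if $d_a=1$) or $u_a=[v_a,x_i]$ with $v_a\in L_{d_a-1}$ (if $d_a\geq 2$). Fix such an index and call $(i,d_a)$ the type of $u_a$.

Suppose for a contradiction that $e$ of the factors have the same type $(i,d)$. We may take them to be $u_1,\dots,u_e$. Since $x_i^e=0$, we have $d\geq 2$. Apply the derivations $z\mapsto[v_a,z]$, for $a=1,\dots,e$, in turn to the equation $x_i^e=0$. By the Leibniz rule, the result is a sum indexed by the maps $\sigma$ from $\{1,\dots,e\}$ to itself, where the $a$-th derivation acts on the factor in position $a\sigma$. The term indexed by $\sigma$ has the form $z_1\cdots z_e$, with
\[z_b\in L_{f_b},\qquad f_b=1+(d-1)\,|\{a\mid a\sigma=b\}|.\]
Note that $f_1+\dots+f_e=ed$. Now multiply on the right by $u_{e+1}\cdots u_q$. If $\sigma$ is not a bijection, then the $f_b$ are not all equal. So $f_1^2+\dots+f_e^2>ed^2$, and the term vanishes by maximality. If $\sigma$ is a bijection, then the term is a rearrangement of $u$ and so equals $u$. Thus $e!\,u=0$, which is impossible since $e<p$.

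Therefore each type occurs at most $e-1$ times, and
\[D\leq(e-1)r(1+2+\dots+c)<erc^2.\qedhere\]
\end{proof}

\begin{cor}\label{soluble}
Let $W$ be an $F$-vector space and let $x_1,\dots,x_r$ be endomorphisms of $W$ such that $x_i^s=0$ for every $i$, where $p\geq 2s$. Suppose that the Lie algebra $\g$ they generate has derived length at most $k\geq 1$. Then every product of $(4sr)^{2^k}$ factors from $\{x_1,\dots,x_r\}$ is zero.
\end{cor}

\begin{proof}
Set $e=2s-1<p$. Then $x_i^e=0$ and $(\ad x_i)^e=0$ for every $i$. Set $a=2er$ and $c_j=a^{2^{j-1}-1}$.

We show by induction that $\g/\g^{(j)}$ is nilpotent of class at most $c_j$. This is clear for $j=1$. The algebra $\g$ acts on $\g^{(j)}/\g^{(j+1)}$ through $\g/\g^{(j)}$. So by Lemma \ref{levi}, every product of $erc_j^2$ of the operators $\ad x_i$ vanishes on this quotient. Hence $\g/\g^{(j+1)}$ has class at most $c_j+erc_j^2\leq ac_j^2=c_{j+1}$.

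In particular $\g$ has class at most $c_k$. Since $erc_k^2\leq a^{2^k-1}\leq(4sr)^{2^k}$, the statement follows from Lemma \ref{levi} applied to $x_1,\dots,x_r$.
\end{proof}

\begin{remark}\label{small}
Lemma \ref{levi} fails for $e=p$. On $F[z]/(z^p)$, multiplication by $z$ and differentiation both have $p$-th power zero, and they generate a Lie algebra of class $2$. However, their commutator is invertible. Corollary \ref{soluble} is the only place in the proof of Theorem \ref{main} where the size of $p$ matters.
\end{remark}

\section{Structure of the subgroups that carry eigenvalues of largest order}

In this section we work under the following hypothesis.

\begin{hp}
Hypothesis \ref{hyp} holds and $P\neq 1$. Let $d$ be the largest multiplicative order of an element of $\Sigma$, and let $V$ be a $\varphi$-invariant abelian normal subgroup of $P$.
\end{hp}

\begin{definition}\label{family}
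Let $\mathcal{H}$ be the set of $\varphi$-invariant subgroups $H$ of $P$ such that $\varphi$ acts irreducibly on $H/\Phi(H)$ with eigenvalues of order $d$. Let $\mathcal{X}$ be the set of $P$-conjugates of the members of $\mathcal{H}$. Let $X$ be the union of the members of $\mathcal{X}$, and set $N=\langle X\rangle$.
\end{definition}

The members of $\mathcal{X}$ need not be $\varphi$-invariant, but they are permuted by $\varphi$. So $X$ is invariant under conjugation, inversion and $\varphi$, and $N$ is a $\varphi$-invariant normal subgroup of $P$. Each $H\in\mathcal{H}$ satisfies $|H/\Phi(H)|\leq p^s$ by Lemma \ref{gain}(3).

\begin{lemma}\label{quotient}
The automorphism induced by $\varphi$ on $P/N$ has no eigenvalue of order $d$.
\end{lemma}

\begin{proof}
Suppose otherwise. Then there is a $\varphi$-invariant elementary abelian section $A/B$ with $N\leq B$ on which $\varphi$ acts irreducibly with an eigenvalue of order $d$. All the eigenvalues on $A/B$ are Galois conjugate, and so they all have order $d$.

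Let $H$ be minimal among the $\varphi$-invariant subgroups with $HB=A$. Then $\Phi(H)\leq H\cap B$. By Maschke's Theorem, the group $(H\cap B)/\Phi(H)$ has a $\varphi$-invariant complement in $H/\Phi(H)$. The minimality of $H$ now gives $H\cap B=\Phi(H)$. Thus $H\in\mathcal{H}$ and $H\leq N\leq B$, a contradiction.
\end{proof}

\begin{lemma}\label{string}
Let $\zeta,\eta\in\Sigma$, where $\zeta$ has order $d$. Then $\eta\zeta^i\notin\Sigma$ for some $0\leq i\leq s$.
\end{lemma}

\begin{proof}
Otherwise two of the elements $\eta,\eta\zeta,\dots,\eta\zeta^s$ coincide, and so $\Sigma$ contains the whole coset $\eta\langle\zeta\rangle$. Since $1\notin\Sigma$, we have $\eta\notin\langle\zeta\rangle$. Hence the cyclic group $C=\langle\eta,\zeta\rangle$ has order greater than $d$. The coset $\eta\langle\zeta\rangle$ generates $C/\langle\zeta\rangle$. Every generator of a quotient of a finite cyclic group lifts to a generator, so this coset contains a generator of $C$. This contradicts the choice of $d$.
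\end{proof}

We now use the rings $R$ and $F$ of Notation \ref{ring}. Conjugation makes $V\otimes R$ a right module for the group ring $RP$. For $H\leq P$, let $I_H$ be the augmentation ideal of $RH$. The map $h\mapsto h-1$ identifies $H/\Phi(H)\otimes F$ with $I_H/(I_H^2+pI_H)$.

\begin{lemma}\label{nilpotent}
Let $H\in\mathcal{X}$. Then there are at most $s$ elements $\xi\in I_H$ whose images span $H/\Phi(H)\otimes F$ and such that each $\xi^s$ annihilates $V\otimes R$.
\end{lemma}

\begin{proof}
Since $V$ is normal in $P$, the statement is preserved by conjugation, and we may assume that $H\in\mathcal{H}$. Then $I_H$ is the direct sum of its $\varphi$-eigenspaces. So a basis of eigenvectors of $H/\Phi(H)\otimes F$ lifts to a set of at most $s$ eigenvectors in $I_H$.

Let $\xi$ be one of these, with eigenvalue $\zeta$. Then $\zeta\in\Sigma$ has order $d$. Let $v\in V\otimes R$ be an eigenvector with eigenvalue $\eta\in\Sigma$. For every $i$, the element $v\xi^i$ lies in the eigenspace of $V\otimes R$ for $\eta\zeta^i$. By Lemma \ref{string}, this eigenspace is zero for some $i\leq s$. Hence $v\xi^s=0$.
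\end{proof}

\begin{theorem}\label{growth}
Suppose that $p\geq 2s$. Let $U$ be a subgroup generated by $t\geq 1$ elements of $X$, and set $c=(4s^3t)^{2^k}$. Then $\gamma_c(U)\leq\C_P(V)$.
\end{theorem}

\begin{proof}
Choose $t$ members of $\mathcal{X}$ containing the given generators of $U$, and let $M$ be the smallest $\varphi$-invariant subgroup containing them. By Lemma \ref{gain}(3), the group $M$ is generated by at most $st$ members of $\mathcal{X}$. So Lemma \ref{nilpotent} provides elements $\xi_1,\dots,\xi_r\in I_M$, with $r\leq s^2t$, whose images span $M/\Phi(M)\otimes F$ and whose $s$-th powers annihilate $V\otimes R$.

Set $V_i=(V\otimes R)I_M^i$ and
\[W=\bigoplus_{i\geq 0}W_i,\qquad\text{where}\quad W_i=V_i/(V_{i+1}+pV_i).\]
Then $W$ is a graded module for the algebra $\bigoplus_i I_M^i/(I_M^{i+1}+pI_M^i)$. Recall that $h-1\in I_M^i$ for every $h\in\gamma_i(M)$, and that the map $h\mapsto h-1$ induces a Lie homomorphism from $L(M)\otimes F$ to this algebra (see \cite[Chapter VIII]{HB}). Let $\g$ be the image of $L(M)\otimes F$ in the endomorphism algebra of $W$. By Lemma \ref{gain}(1), the Lie algebra $\g$ has derived length at most $k$.

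Let $x_i$ be the endomorphism of degree one that $\xi_i$ induces on $W$. The $x_i$ span the image of $M/\Phi(M)\otimes F$, so they generate $\g$. Also $x_i^s=0$ for every $i$. By Corollary \ref{soluble}, every product of $c$ of the $x_i$ is zero. Since $W_c$ is spanned by the images of $W_0$ under such products, we get $W_c=0$, that is, $V_c=V_{c+1}+pV_c$.

The ideal $I_M+pRM$ acts nilpotently on $V\otimes R$, and hence $V_c=0$. Thus $I_M^c$ annihilates $V\otimes R$, and $\gamma_c(U)\leq\gamma_c(M)\leq\C_P(V)$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{finite}}

In the next lemma we assume Hypothesis \ref{hyp}, with $P\neq 1$ and $p\geq 2s$, and we take $X$ and $N$ as in Definition \ref{family}.

\begin{lemma}\label{layer}
The group $N$ has derived length at most $2^{k+3}m^2+2$.
\end{lemma}

\begin{proof}
By a theorem of Thompson (\cite[Theorem 5.3.11]{Gor}), the group $P$ has a characteristic subgroup $C$ such that $[P,C]\leq\Z(C)$ and $\C_P(C)=\Z(C)$. Set $V=\Z(C)$. Then $\C_P(V)$ stabilizes the series $1\leq V\leq C$. So its derived subgroup is contained in $\C_P(C)=V$, and $\C_P(V)$ has derived length at most $2$.

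Set $j=2^{k+3}m$ and $t=1+js2^{m+1}\leq js2^{m+2}$. Since $m\geq 2$, $k\leq m/2$ and $\log_2 s\leq m/2$, we have
\[\log_2(4s^3t)\leq 7+4\log_2s+m+k+\log_2m\leq 8m.\]
Hence $(4s^3t)^{2^k}\leq 2^j$. By Theorem \ref{growth}, any $t$ elements of the image of $X$ in $P/\C_P(V)$ generate a subgroup of class less than $2^j$. So Theorem \ref{criterion}, applied to $P/\C_P(V)$, gives $N^{(jm)}\leq\C_P(V)$. Therefore $N^{(jm+2)}=1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
We may assume that $P\neq 1$ and, by Lemma \ref{reduction}, that Hypothesis \ref{hyp} holds. By Lemma \ref{quotient}, the automorphism $\varphi$ has fewer eigenvalues on $P/N$ than on $P$. So by Lemma \ref{layer} and induction on $|\Sigma|$, the group $P$ has derived length at most $|\Sigma|(2^{k+3}m^2+2)$. Since $|\Sigma|\leq s\leq k$ and $m=sk2^k$, this number is at most
\[s(8s^2k^22^{3k}+2)\leq 10k^52^{3k}\leq 2^{8(k+1)}=2^{2^{s+3}}.\]
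If $\varphi$ has order $n$, then its eigenvalues are $n$-th roots of unity different from $1$. So we can take $s=n-1$, and the last statement follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{finite}}]
The group $G$ is soluble by \cite{Row}, and its Fitting height is bounded in terms of $n$ by \cite{Dade}. Each factor of the Fitting series of $G$ is the direct product of its Sylow subgroups. The given automorphism induces on each of these a fixed-point-free automorphism of order dividing $n$. By Theorems \ref{split} and \ref{main}, each factor has derived length at most $2^{2^{n+2}}$. Hence the derived length of $G$ is bounded in terms of $n$.
\end{proof}

\end{document}
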